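\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{assume}{Assumption}[section]
\newtheorem{alphlemma}{Lemma}
\renewcommand{\thealphlemma}{\Alph{alphlemma}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sharp weighted restriction estimates]
{Sharp weighted restriction estimates \\ for the sphere in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier extension operator of the unit sphere in $\R^n$
satisfies a weighted $L^2$ estimate with no power loss for all weights of
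dimension $\alpha \leq n/2-c_0(\log n)/n$, where $c_0$ is an absolute
constant. Such an estimate is false for $\alpha>n/2$. It was previously known
for $\alpha \leq (n-1)/2$, which is the exact range for the paraboloid. As a
corollary, we determine the decay rate of the spherical means of Fourier
transforms of $\alpha$-dimensional measures for the same values of $\alpha$.
We also obtain a global $L^2(S) \to L^p$ estimate for weights of dimension
$n/2$ when $p>2+O(n^{-2}\log n)$. The proof uses Fisher information to
establish an inverse theorem for entropy whose constant does not depend on
the dimension.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in weighted restriction theory is how large a set can be
before solutions of the Helmholtz equation are able to accumulate $L^2$ mass
on it. Let $S$ be the unit sphere in $\R^n$, $\sigma$ be its surface measure,
and
\[
Ef(x)=\int e^{-2\pi i x\cdot \xi} f(\xi)\, d\sigma(\xi).
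\]
For a positive Borel measure $\nu$ on $\R^n$, such as $\nu=H\,dx$ with $H$ a
weight, let
\[
A_\alpha(\nu)=\sup_{x\in\R^n,\ r\geq 1} r^{-\alpha}\,\nu(B(x,r)).
\]
The question is then for which $\alpha$ one has
\begin{equation}
\label{lossless}
\int_{B(0,R)} |Ef|^2 d\nu \leq C_\epsilon R^\epsilon A_\alpha(\nu)
\|f\|_{L^2(S)}^2
\end{equation}
for all $\epsilon>0$, $R \geq 1$, $\nu$, and $f$. By duality, this is the
question of when the spherical means of the Fourier transform of every
$\alpha$-dimensional measure decay at the fastest possible rate,
$R^{-\alpha}$.

In 1987, Mattila \cite{M87} used the decay of $\widehat\sigma$ to obtain this
rate for $\alpha\leq (n-1)/2$. Examples built from lattice points show that
(\ref{lossless}) fails for $\alpha>n/2$ \cite{IR,LR}. The interval between
these two values is of particular interest, because (\ref{lossless}) with
$\alpha=n/2$ implies Falconer's distance set conjecture. Bilinear estimates,
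polynomial partitioning, and decoupling have all improved the known weighted
estimates for larger $\alpha$, but none of them has extended (\ref{lossless})
past $(n-1)/2$. There is a reason for this. These methods apply equally to the
paraboloid, for which (\ref{lossless}) fails as soon as $\alpha>(n-1)/2$
\cite{BBCRV}.

In this paper we show that the sphere behaves differently. We prove
(\ref{lossless}) for
\[
\alpha \leq \frac n2 - c_0\,\frac{\log n}{n}.
\]
Thus the interval in which (\ref{lossless}) is undecided, which had length
$1/2$, now has length tending to zero as $n \to \infty$. The consequences for
spherical means are stated in Corollary \ref{decay}.

Our starting point was a question of Shayya \cite{Sh17}. He proved a local
$L^2(S)\to L^3(H\,dx)$ estimate for weights of dimension $3/2$ in $\R^3$, and
asked whether weights of dimension $n/2$ in $\R^n$ admit such an estimate with
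$p=2n/(n-1)$. They do \cite{DGOWWZ,Sh21}. Corollary \ref{global} shows that for
the sphere in high dimensions this exponent can be lowered to
$2+O(n^{-2}\log n)$.

\subsection{The main theorem}

\begin{thm}
\label{main}
There is an absolute constant $c_0 \geq 20$ with the following property. Let
$n \geq 2$ and
\[
\alpha_n=\frac n2-c_0\,\frac{\log n}{n}.
\]
Then there is a constant $C=C(n)$ such that
\[
\int_{B(0,R)} |Ef|^2 d\nu \leq C (\log R)^{C} A_\alpha(\nu)\,
\|f\|_{L^2(S)}^2
\]
whenever $0<\alpha\leq\alpha_n$, $R\geq 2$, $f\in L^2(S)$, and $\nu$ is a
positive Borel measure on $\R^n$.
\end{thm}

The constant $c_0$ is effective, but it is large and we have not computed it.
The theorem is new in all dimensions for which $c_0 \log n<n/2$. It gives
nothing new in low dimensions, and it leaves open the range
$\alpha_n<\alpha\leq n/2$. Some restriction on the dimension is unavoidable,
since for $n=2$ and $n=3$ Mattila's range is sharp (see \cite{Du}). Note that
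$\alpha_n>0$ forces $n\geq 10$, which we assume in all the proofs.

\subsection{Methodology}

The proof has four main steps.

Step one writes a smoothed version of $\widehat\sigma$ as an integral in time
of the Schr\"odinger kernel of $\R^n$, as is done in the circle method. This
uses the fact that $S$ is a level set of $|\xi|^2$. At a time $t$ near $R$, the
Schr\"odinger kernel is essentially the Fourier matrix
$R^{-n/2}e^{-2\pi i\theta x\cdot y/R}$, with $\theta\approx R/t$. The trivial
bound for its norm on an $\alpha$-dimensional set is $R^{\alpha-n/2}$. So it is
enough to show that each pair of points interacts only for a set of times of
measure $R^{O(\log n/n)}$.

Step two decomposes the support of the weight into a negligible remainder and
sets with small difference set, which we call blocks. We allow losses of
$R^{O(1)}$ with an absolute exponent. These are small compared with the size
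$R^{n/2}$ of a block, and this is how the high dimension is used. The link
between large Fourier matrices and additive structure is familiar from the work
of Bourgain \cite{B10} and of Dyatlov and Zahl \cite{DyZ}.

Step three attaches to each block $P$ and each scale $e^u$ a matrix
$0\leq D_P(u)\leq \Id$, which records the directions that $P$ fills at that
scale. We prove three facts. First, $D_P(u)$ is close to an orthogonal
projection at most scales. Second, if $P$ and $Q$ interact at one time, then
$D_P$ and $D_Q$ are complementary at dual scales. Third, if they interact at
many times, then $D_P$ and $D_Q$ are nearly constant, with sum close to $\Id$,
over a long range of scales. This last situation does occur, for instance when
$P$ and $Q$ are orthogonal subspaces. It cannot occur when $D_P$ and $D_Q$ have
the same averages, because $\frac12\Id$ is far from being a projection.

Step four colors the blocks according to the averages of $D_P$. The number of
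colors depends only on $n$. Since the left-hand side of (\ref{lossless}) is
additive in $\nu$, we may treat one color at a time, and an induction on $R$
finishes the proof.

The first fact in step three is an inverse theorem in the spirit of those of
Bourgain \cite{B10} and Hochman \cite{Ho}. We need a version that is linear in
the entropy increment, with a constant independent of $n$. This is Proposition
\ref{inverse}. Its proof uses the projection identity behind the Blachman--Stam
inequality \cite{Bl}, and a Hermite expansion argument that goes back to Brown
\cite{Br}. Entropy after smoothing, and its relation to variance, has also been
used for fractal measures by Kittle and Kogler \cite{KK}. The second fact rests
on a directional form of an identity of Carlen \cite{Ca}.

\subsection{Notation}

We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on $n$ (and, in
Section 4, on the exponents). In contrast, \emph{the constants in $O(\cdot)$
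are absolute}. We put $e(t)=e^{2\pi i t}$. The symbol $|U|$ denotes cardinality
or Lebesgue measure, and $N(U)$ is the number of cubes $k+[0,1)^n$, $k\in\Z^n$,
that meet $U$. For matrices, $\|\cdot\|$ is the operator norm, $\|\cdot\|_1$ is
the trace norm, and inequalities are meant in the sense of quadratic forms.

\section{Global restriction estimates}

The logarithm in Theorem \ref{main} disappears when $p>2$.

\begin{coro}
\label{global}
Suppose $\alpha_n>0$, $0<\alpha\leq n$, and $p>2\max(1,\alpha/\alpha_n)$. Then
\[
\int_{\R^n} |Ef|^p d\nu \leq C(n,\alpha,p)\, A_\alpha(\nu)\, \|f\|_{L^2(S)}^p
\]
for all $f\in L^2(S)$ and all positive Borel measures $\nu$.
\end{coro}

For $(n-1)/2\leq\alpha\leq n/2$, the previously known range was
$p>4\alpha/(n-1)$ \cite{Sh21}. The condition $p\geq 2$ is necessary
\cite{Sh21}, so for $\alpha\leq\alpha_n$ the corollary is sharp up to the
endpoint. At $\alpha=n/2$ it gives $p>n/\alpha_n=2+O(n^{-2}\log n)$ as
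$n \to \infty$.

\section{Applications in geometric measure theory}

For a positive measure $\mu$ supported in $B(0,1)$, let $\|\mu\|$ be its total
mass and $\mathcal C_\alpha(\mu)=\sup_{x,\,r>0} r^{-\alpha}\mu(B(x,r))$. Let
$\beta_n(\alpha)$ be the supremum of the numbers $\beta$ such that
\[
\int |\widehat\mu(R\xi)|^2 d\sigma(\xi)\leq C_\beta R^{-\beta}\,
\mathcal C_\alpha(\mu)\|\mu\|
\]
for all such $\mu$ and all $R\geq 1$. Mattila's problem is to determine
$\beta_n(\alpha)$. One always has $\beta_n(\alpha)\leq\alpha$
\cite[Chapter 15]{M15}.

In the plane the problem was solved by Mattila \cite{M87} and Wolff \cite{W}.
For $n\geq 3$, the exact value has been known only for $\alpha\leq (n-1)/2$,
where it equals $\alpha$. For larger $\alpha$, lower bounds were obtained in
\cite{E,LR,DGOWWZ,DZ}, among other papers. The best of them, due to Mattila and
to Du and Zhang, are
\begin{equation}
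\label{known}
\beta_n(\alpha)\geq \max\Big(\frac{n-1}{2},\,\frac{(n-1)\alpha}{n}\Big)
\qquad \Big(\alpha \geq \frac{n-1}{2}\Big).
\end{equation}
In the other direction, Luc\`a and Rogers \cite{LR} proved that
\begin{equation}
\label{upper}
\beta_n(\alpha)\leq\alpha-\frac{2\alpha-n}{n}\qquad (n\geq 4,\ \alpha\geq n/2),
\end{equation}
and Du \cite{Du} improved this bound. A proof of Falconer's conjecture, which
originally motivated the problem, has recently been announced in \cite{OA}.
That argument discards exceptional pairs of points, and its stated results do
not concern $\beta_n$.

\begin{coro}
\label{decay}
Suppose $0<\alpha\leq\alpha_n$, and $\mu$ is a positive measure supported in
$B(0,1)$. Then, with $C=C(n)$,
\[
\int|\widehat\mu(R\xi)|^2 d\sigma(\xi)\leq C(\log R)^C R^{-\alpha}\,
\mathcal C_\alpha(\mu)\|\mu\| \qquad (R\geq 2).
\]
Consequently, $\beta_n(\alpha)=\alpha$ for $0<\alpha\leq\alpha_n$, and
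$\beta_n(\alpha)\geq\alpha_n$ for $\alpha\geq\alpha_n$.
\end{coro}

For large $n$ this improves (\ref{known}) whenever
$(n-1)/2<\alpha<n\alpha_n/(n-1)$. Together with (\ref{upper}), it gives
\[
\sup\{\alpha:\beta_n(\alpha)=\alpha\}=\frac n2-O\Big(\frac{\log n}{n}\Big).
\]
For the paraboloid, the decay rate is at most $(n-1)(\alpha+1)/(n+1)<\alpha$
when $\alpha>(n-1)/2$ (see \cite{BBCRV,Du}). So in every sufficiently high
dimension the sphere and the paraboloid have different decay rates. To our
knowledge, this was not previously known in any dimension.

\begin{coro}
\label{diff}
Let $K_1,K_2\subset\R^n$ be compact sets whose Hausdorff dimensions satisfy
$\dim K_1+\dim K_2>n$ and $\dim K_2>n/2+c_0(\log n)/n$. Then $gK_1-K_2$ has
positive Lebesgue measure for almost every orthogonal transformation $g$.
\end{coro}

Mattila \cite{M22} obtained this conclusion when $\dim K_1+\dim K_2>n$ and
$\dim K_2>(n+1)/2$, and also when $\frac{n-1}{n}\dim K_1+\dim K_2>n$.

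\section{Proofs of the corollaries}

We use Theorem \ref{main} in its dual form. If $\nu$ is supported in a ball of
radius $R \geq 2$ and $\alpha\leq\alpha_n$, then
\begin{equation}
\label{dual}
\|\widehat{g\,d\nu}\|_{L^2(S)}^2\leq C(\log R)^C A_\alpha(\nu)\,
\|g\|_{L^2(\nu)}^2 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{global}]
We argue with level sets, as in \cite{B91,Sh21}. We may assume that
$\alpha\geq\alpha_n$, that $\nu$ is finite, and that
$A_\alpha(\nu)=\|f\|_{L^2(S)}=1$. Then $|Ef|\leq\sigma(S)^{1/2}$. For
$0<\lambda\leq\sigma(S)^{1/2}$, let $\nu_\lambda$ be the restriction of $\nu$
to $\{|Ef|>\lambda\}$, and let $m=\|\nu_\lambda\|$. For $r \geq 1$ we have
$\nu_\lambda(B(x,r))\leq\min(r^\alpha,m)$, so
$A_{\alpha_n}(\nu_\lambda)\leq m^{1-\alpha_n/\alpha}$. For a suitable $g$ with
$|g|=1$,
\[
\lambda^2m^2\leq\Big|\int g\,Ef\,d\nu_\lambda\Big|^2
\leq\|\widehat{g\,d\nu_\lambda}\|_{L^2(S)}^2
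=\iint\widehat\sigma(x-y)g(x)\overline{g(y)}\,d\nu_\lambda(x)d\nu_\lambda(y).
\]

Let $\Phi(z)=\prod_i(1-|z_i|/R)_+$. Tile $\R^n$ by cubes of side $R$, apply
(\ref{dual}) on each cube, sum, and average over the translates of the tiling.
This shows that the double integral with $\widehat\sigma\Phi$ in place of
$\widehat\sigma$ is $\lesssim(\log R)^Cm^{2-\alpha_n/\alpha}$. Also,
$|\widehat\sigma(z)|\lesssim|z|^{-1}$, so
$|\widehat\sigma(1-\Phi)|\lesssim R^{-1}$. Hence
\[
\lambda^2m^2\lesssim(\log R)^Cm^{2-\alpha_n/\alpha}+R^{-1}m^2 .
\]
Taking $R$ to be a large multiple of $\lambda^{-2}$, we get
$m\lesssim(\lambda^{-2}\log^C(2+\lambda^{-1}))^{\alpha/\alpha_n}$. The
corollary follows on integrating against $\lambda^{p-1}d\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{decay}]
Let $\nu$ be the image of $\mu$ under $x\mapsto Rx$. Then
$A_\alpha(\nu)\leq R^{-\alpha}\mathcal C_\alpha(\mu)$, and we apply
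(\ref{dual}) with $g=1$. For the last assertion, note that
$\mathcal C_{\alpha_n}(\mu)\leq\mathcal C_\alpha(\mu)$ if $\alpha\geq\alpha_n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{diff}]
Choose $0<\alpha<\min(\dim K_1,\alpha_n)$ and $t<\dim K_2$ with $\alpha+t>n$.
By Frostman's lemma there are probability measures $\mu_i$ on $K_i$ such that
$\mathcal C_\alpha(\mu_1)<\infty$ and $\mu_2$ has finite $t$-energy. By
Corollary \ref{decay},
\[
\iint|\widehat{\mu_1}(g^{-1}\xi)|^2|\widehat{\mu_2}(\xi)|^2\,d\xi\,dg
\lesssim\mathcal C_\alpha(\mu_1)\int(1+|\xi|)^{t-n}|\widehat{\mu_2}(\xi)|^2d\xi
<\infty .
\]
So for almost every $g$, the set $gK_1-K_2$ carries a probability measure with
an $L^2$ density.
\end{proof}

\section{The profile of a random vector}

All random vectors in this section take values in $\R^n$ and have finite second
moments. The letters $G,G'$ denote standard Gaussian vectors, independent of
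each other and of everything else. Given a random vector $Z$ and $u\in\R$, let
$\Gamma=\Ex[G\mid Z+e^uG]$ and
\[
J_Z(u)=\Ex[\Gamma\Gamma^t]=\Ex[\Gamma G^t],\qquad
D_Z(u)=\Id-J_Z(u)=\Ex[(G-\Gamma)(G-\Gamma)^t].
\]
We call $D_Z$ the \emph{profile} of $Z$. To picture it, suppose that near the
scale $e^u$ the law of $Z$ looks like Lebesgue measure on well separated
translates of a subspace $V$. Observing $Z+e^uG$ then reveals the $V^\perp$
component of $G$ and nothing else, so $D_Z(u)$ is close to the projection onto
$V$.

Clearly $0\leq D_Z\leq\Id$, and $D_{cZ}(u)=D_Z(u-\log c)$ for $c>0$. If $p$ is
the density of $Z+e^uG$, then differentiation under the integral sign gives
$\Gamma=-e^u\nabla\log p(Z+e^uG)$. So $J_Z$ is a normalized Fisher information
matrix:
\begin{equation}
\label{fisher}
J_Z(u)=e^{2u}\int\frac{\nabla p\,(\nabla p)^t}{p}\,dx .
\end{equation}
We let $\HH_Z(u)=I(Z;Z+e^uG)$ be the mutual information. It equals the
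differential entropy of $e^{-u}Z+G$ minus that of $G$. The following is the
integrated form of de Bruijn's identity.

\begin{alphlemma}[{see \cite[Theorem 2]{GSV}}]
\label{debruijn}
For all $u\in\R$, $\HH_Z(u)=\int_u^\infty\tr D_Z(v)\,dv$.
\end{alphlemma}

\begin{lemma}
\label{entropy}
{\rm (i)} If $\Prob(Z\in B(x,e^u))\leq q$ for all $x$, then
$\HH_Z(u)\geq\log(1/q)-C(n)$.

{\rm (ii)} We have $\HH_Z(u)\leq\frac n2\log(1+e^{-2u}\Ex|Z|^2/n)$.

{\rm (iii)} If $\Prob(Z\notin U)\leq1/n$, then
\[
\HH_Z(0)\leq\log(N(U)+1)+n+\tfrac12\log(1+\Ex|Z|^2).
\]
\end{lemma}

\begin{proof}
In (i), the density of $e^{-u}Z+G$ is $\lesssim q$. Part (ii) holds because
Gaussians maximize entropy for a given second moment.

For (iii), let $\kappa$ be the unit lattice cube containing $Z$ if $Z\in U$,
and an extra symbol otherwise. Then
$\HH_Z(0)\leq\log(N(U)+1)+I(Z;Z+G\mid\kappa)$. By (ii) and translation
invariance, the cubes contribute at most $\frac n2\log2$ to the last term. If
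$q=\Prob(Z\notin U)>0$, the extra symbol contributes at most
$\frac{qn}{2}\log(1+\Ex|Z|^2/(qn))$. This is an increasing function of $qn$,
and $qn\leq1$.
\end{proof}

\begin{lemma}
\label{compare}
If $Z$ and $Z'$ are independent, then $D_{Z+Z'}\geq D_Z$, and
\[
\int_0^\infty\|D_Z(u)-D_{Z'}(u)\|_1du\leq2\HH_{Z+Z'}(0)-\HH_Z(0)-\HH_{Z'}(0).
\]
\end{lemma}

\begin{proof}
Since $\Gamma=\Ex[G\mid Z+e^uG,Z']$, we have
\begin{equation}
\label{tower}
\Ex[G\mid Z+Z'+e^uG]=\Ex[\Gamma\mid Z+Z'+e^uG].
\end{equation}
So $J_{Z+Z'}\leq J_Z$ by Jensen's inequality. It follows that
$\|D_Z-D_{Z'}\|_1\leq\tr(2D_{Z+Z'}-D_Z-D_{Z'})$, and we apply Lemma
\ref{debruijn}.
\end{proof}

We now come to the inverse theorem. It says that if adding an independent copy
of $Z$ increases the entropy only a little, then $D_Z$ is nearly a projection
at most scales.

\begin{prop}
\label{inverse}
If $Z'$ is an independent copy of $Z$, then
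\[
\int_0^\infty\tr\big(D_Z(u)-D_Z(u)^2\big)du\leq4\big(\HH_{Z+Z'}(0)-\HH_Z(0)\big).
\]
\end{prop}

\begin{proof}
Fix $u$, and put $r=e^u$, $J=J_Z(u)$,
\[
\delta_1=\tr\big(J-J_{Z+Z'}(u)\big),\qquad
\delta_2=\tr\big(J-J_{Z+Z'}(u+\log\sqrt2)\big).
\]
By Lemma \ref{debruijn}, the integrals of $\delta_1$ and $\delta_2$ over
$u\geq0$ are each at most $\HH_{Z+Z'}(0)-\HH_Z(0)$. Since $D_Z-D_Z^2=J-J^2$, it
suffices to prove that
\begin{equation}
\label{pointwise}
\tr(J-J^2)\leq2\delta_1+2\delta_2 .
\end{equation}
Write $\Gamma=\Psi(Z+rG)$, and define the function $g$ by
$g(G)=\Ex[\Gamma\mid G]$.

We first show that $\Gamma$ is close to $g(G)$. Let
$W_1=\Ex[G\mid Z+Z'+rG]$. By (\ref{tower}), $\Ex|\Gamma-W_1|^2=\delta_1$. By
symmetry, $\Ex|\Psi(Z'+rG)-W_1|^2=\delta_1$ as well. Given $G$, the vectors
$\Psi(Z+rG)$ and $\Psi(Z'+rG)$ are independent and identically distributed.
Therefore
\begin{equation}
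\label{noiseonly}
\Ex|\Gamma-g(G)|^2=\tfrac12\Ex|\Psi(Z+rG)-\Psi(Z'+rG)|^2\leq2\delta_1 .
\end{equation}

Next we show that $g$ is close to a linear function. Put
\[
\bar G=\frac{G+G'}{\sqrt2},\quad
U=\frac{\Psi(Z+rG)+\Psi(Z'+rG')}{\sqrt2},\quad
W_2=\Ex[\bar G\mid Z+Z'+\sqrt2\,r\bar G].
\]
Since $U=\Ex[\bar G\mid Z+rG,Z'+rG']$, the vector $W_2$ is a conditional
expectation of $U$. The two terms of $U$ are independent and have mean zero, so
$\Ex|U|^2=\tr J$. Hence $\Ex|U-W_2|^2=\delta_2$. Conditioning on $(G,G')$, we
see that $(g(G)+g(G'))/\sqrt2$ lies within $L^2$ distance $\delta_2^{1/2}$ of
$\Ex[W_2\mid G,G']$, which is a function of $\bar G$ alone.

Expand $g=\sum_{k\geq1}g_k$, where the components of $g_k$ lie in the $k$th
Hermite subspace, and let $a_k=\Ex|g_k(G)|^2$. Mehler's formula gives
\[
\Ex[g_k(G)\mid\bar G]=\Ex[g_k(G')\mid\bar G]=2^{-k/2}g_k(\bar G).
\]
So the squared distance from $(g(G)+g(G'))/\sqrt2$ to the functions of $\bar G$
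is $\sum_k(1-2^{1-k})a_k$, and hence $\sum_{k\geq2}a_k\leq2\delta_2$.

Finally, $\Ex[g(G)G^t]=\Ex[\Gamma G^t]=J$. So $g_1(G)=JG$ and $a_1=\tr J^2$.
Using (\ref{noiseonly}), we conclude that
\[
\tr J=\Ex|\Gamma-g(G)|^2+a_1+\sum_{k\geq2}a_k\leq2\delta_1+\tr J^2+2\delta_2,
\]
which is (\ref{pointwise}).
\end{proof}

\begin{lemma}
\label{smallshift}
For $0<\epsilon\leq1$,
\[
\int_0^\infty\|D_Z(u+\epsilon)-D_Z(u)\|_1du
\leq14\int_0^\infty\tr\big(D_Z(u)-D_Z(u)^2\big)du .
\]
\end{lemma}

\begin{proof}
Let $c=e^{-\epsilon}$, $s=\sqrt{1-c^2}$, $J=J_Z(u)$, and
\[
\widetilde G=cG+sG',\qquad Y=Z+e^{u+\epsilon}\widetilde G,\qquad
W=\Ex[\widetilde G\mid Y].
\]
The vector $sG-cG'$ is independent of $(Z,\widetilde G)$, so
$\Ex[G\mid Y]=cW$ and $\Ex[G'\mid Y]=sW$. Since $Y$ is a function of
$(Z+e^uG,G')$, we also have $\Ex[\Gamma\mid Y]=cW$. Thus
$W=\Ex[c^{-1}(\Id-s^2J)\Gamma+sJG'\mid Y]$, and Jensen's inequality gives
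\begin{align*}
J_Z(u+\epsilon)&\leq c^{-2}J(\Id-s^2J)^2+s^2J^2\\
&=J+s^2c^{-2}(J-J^2)(\Id-s^2J)\;\leq\;J+7(J-J^2).
\end{align*}
In other words, $D_Z(u+\epsilon)-D_Z(u)+7(J-J^2)\geq0$. Therefore
\[
\|D_Z(u+\epsilon)-D_Z(u)\|_1\leq\tr\big(D_Z(u+\epsilon)-D_Z(u)\big)+14\tr(J-J^2).
\]
The first term on the right has integral $\HH_Z(\epsilon)-\HH_Z(0)\leq0$.
\end{proof}

The last result of this section is an uncertainty principle that holds at each
scale and in each direction. The computation is a directional version of the
one in \cite{Ca}.

\begin{prop}
\label{uncertainty}
Let $\psi$ be a Schwartz function with $\|\psi\|_{L^2}=1$, and let $Z$ and
$\Xi$ have densities $|\psi|^2$ and $|\widehat\psi|^2$. Then
\[
D_Z(u)+D_\Xi(-u-\log4\pi)\geq\Id\qquad(u\in\R).
\]
\end{prop}

\begin{proof}
Let $r=e^u$ and $\gamma(y)=(2\pi r^2)^{-n/4}e^{-|y|^2/(4r^2)}$. Then $\gamma^2$
and $|\widehat\gamma|^2$ are the densities of $rG$ and $G/(4\pi r)$. Fix a unit
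vector $\omega$, and define
\begin{align*}
V(x,\xi)&=\int\psi(x+y)\gamma(y)e(-y\cdot\xi)\,dy,\\
V_\omega(x,\xi)&=\int\psi(x+y)\frac{\omega\cdot y}{r}\gamma(y)e(-y\cdot\xi)\,dy .
\end{align*}
By Plancherel's theorem, $\iint|V_\omega|^2=1$, and $p=|V|^2$ is a probability
density whose marginals $p_1(x)$ and $p_2(\xi)$ are the densities of $Z+rG$ and
$\Xi+G/(4\pi r)$. Integration by parts and direct differentiation give
\[
\omega\cdot\nabla_xV=\frac{1}{2r}V_\omega+2\pi i(\omega\cdot\xi)V,\qquad
\omega\cdot\nabla_\xi V=-2\pi irV_\omega .
\]
Hence $r\,\omega\cdot\nabla_xp=\operatorname{Re}(\overline VV_\omega)$ and
$(4\pi r)^{-1}\omega\cdot\nabla_\xi p=\operatorname{Im}(\overline VV_\omega)$.
It follows that
\[
\iint_{p>0}\frac{r^2(\omega\cdot\nabla_xp)^2
+(4\pi r)^{-2}(\omega\cdot\nabla_\xi p)^2}{p}\,dx\,d\xi
\leq\iint|V_\omega|^2=1 .
\]
By the Cauchy--Schwarz inequality,
$(\omega\cdot\nabla p_1)^2/p_1\leq\int_{p>0}(\omega\cdot\nabla_xp)^2p^{-1}d\xi$,
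and similarly for $p_2$. So (\ref{fisher}) gives
$\omega\cdot J_Z(u)\omega+\omega\cdot J_\Xi(-u-\log4\pi)\omega\leq1$.
\end{proof}

\section{The block decomposition}

In this section and the next two, we work under the following assumption.

\begin{assume}
\label{setup}
The number $R$ is sufficiently large in terms of $n$, and $X$ is a subset of
$\Z^n\cap[0,R)^n$ such that
\[
|X\cap B(x,r)|\leq R\,r^{n/2}\qquad(x\in\R^n,\ r\geq1).
\]
\end{assume}

We put $L=\log R$ and $\Theta=[1,R^{2/n}]$. We write $a\preceq b$ if
$a\leq R^{O(1)}b$, where the exponent is absolute. Since $R$ is large,
multiplicative constants depending on $n$ are absorbed by $\preceq$, and
additive ones by $O(L)$. For example, $|X|\leq R^{n/2+2}$.

The goal of these three sections is the following theorem.

\begin{thm}
\label{coloring}
There is an absolute constant $C_0$ such that $X$ can be partitioned into
$\lesssim1$ classes with the following property. For each class $Y$ there are
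closed sets $T(x,y)\subset\Theta$, $x,y\in Y$, such that

{\rm (i)} $|T(x,y)|\leq R^{-1+C_0(\log n)/n}$ for all $x,y\in Y$;

{\rm (ii)} for each $\theta\in\Theta$, the matrix
$\big(e(\theta x\cdot y/R)\,1_{\theta\notin T(x,y)}\big)_{x,y\in Y}$ has norm
at most $R^{n/2-3}$.
\end{thm}

We need three standard facts: the Balog--Szemer\'edi--Gowers theorem, the
Pl\"unnecke--Ruzsa inequality, and Ruzsa's triangle inequality.

\begin{alphlemma}[{see \cite[Chapters 2 and 6]{TV}}]
\label{additive}
Let $K\geq2$, and let all sets below be finite non-empty subsets of an abelian
group.

{\rm (i)} If the equation $y_1-y_2=y_3-y_4$ has at least $|Y|^3/K$ solutions in
$Y$, then there is a set $P\subset Y$ with $|P|\geq K^{-O(1)}|Y|$ and
$|P-P|\leq K^{O(1)}|Y|$.

{\rm (ii)} If $|P-P|\leq K|P|$, then any sumset $P\pm P\pm\dots\pm P$ with $k$
terms has at most $K^k|P|$ elements.

{\rm (iii)} We have $|U-W|\,|V|\leq|U-V|\,|V-W|$.
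\end{alphlemma}

By rounding to the lattice, (iii) implies that for bounded subsets of $\R^n$,
\begin{equation}
\label{ruzsa}
N(U-W)N(V)\lesssim N(U-V)N(V-W).
\end{equation}

For a function $a$ on $X$, let $\widehat a(\xi)=\sum_xa(x)e(-x\cdot\xi)$. The
next lemma is a form of the large sieve.

\begin{lemma}
\label{sieve}
If $\mathcal E\subset B(0,R^{1+3/n})$ is $1$-separated, then
\[
\sum_{x\in X}\Big|\sum_{\eta\in\mathcal E}c_\eta e(x\cdot\eta/R)\Big|^2
\preceq R^n\sum_\eta|c_\eta|^2
\quad\text{and}\quad
\sum_{\eta\in\mathcal E}|\widehat a(\eta/R)|^2\preceq R^n\|a\|_{\ell^2}^2 .
\]
\end{lemma}

\begin{proof}
The two inequalities are dual to each other. Let $\Phi\geq0$ be a Schwartz
function with $\Phi\geq1$ on $[0,1]^n$ and $\widehat\Phi$ supported in
$B(0,1)$. By Poisson summation, the left-hand side of the first inequality is
at most
\[
R^n\sum_{\eta,\eta'}\sum_{k\in\Z^n}|c_\eta c_{\eta'}|\,
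|\widehat\Phi(Rk-\eta+\eta')| .
\]
For each $\eta$, only $\lesssim R^3$ pairs $(k,\eta')$ contribute, and the same
holds with $\eta$ and $\eta'$ interchanged. Schur's test finishes the proof.
\end{proof}

For $P,Q\subset X$ and $\theta\in\Theta$, let $\MM_\theta(P,Q)$ be the matrix
$(e(\theta x\cdot y/R))_{x\in P,\,y\in Q}$.

\begin{lemma}
\label{extract}
There is an absolute constant $C_1$ such that the following holds. If
$Y\subset X$ and $\|\MM_\theta(Y,Y)\|>R^{n/2-3}$ for some $\theta\in\Theta$,
then $Y$ contains a set $P$ with
\begin{equation}
\label{block}
|P|\geq R^{n/2-C_1}\qquad\text{and}\qquad|P-P|\leq R^{n/2+C_1}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\MM=\MM_\theta(Y,Y)$. The norm of $\MM^*\MM$ is at most its
Hilbert--Schmidt norm, so
\[
R^{2n-12}\leq\sum_{y,y'\in Y}\big|\widehat{1_Y}(\theta(y-y')/R)\big|^2 .
\]
There are at most $R^{n+4}$ terms, each at most $R^{n+4}$. So at least
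$\frac12R^{n-16}$ of the terms are at least $\frac12R^{n-16}$. Since
$\theta\Z^n$ is $1$-separated, Lemma \ref{sieve} shows that the corresponding
differences $y-y'$ take $\preceq|Y|\preceq R^{n/2}$ values. By the
Cauchy--Schwarz inequality, the equation $y_1-y_2=y_3-y_4$ has
$\succeq R^{3n/2}\succeq|Y|^3$ solutions in $Y$. In particular
$|Y|\succeq R^{n/2}$, and we apply Lemma \ref{additive}(i).
\end{proof}

We call a set $P\subset X$ satisfying (\ref{block}) a \emph{block}. We say that
$\theta\in\Theta$ is \emph{resonant} for a pair of blocks $(P,Q)$ if
\[
\|\MM_\theta(P,Q)\|\geq R^{n/2-C_1-5}.
\]
Let $Z_P$ be a uniformly distributed point of $P$. We write $D_P$ and $\HH_P$
for $D_{Z_P}$ and $\HH_{Z_P}$. By Lemma \ref{additive}(ii), any sumset
$P\pm\dots\pm P$ with at most four terms has $\preceq R^{n/2}$ elements. We use
this without further comment.

\begin{lemma}
\label{blockprofile}
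Let $P$ be a block.

{\rm (i)} We have $\HH_P(0)\leq\frac n2L+O(L)$, $\HH_P(L)=O(L)$, and
$\HH_P(u)\geq\frac n2(L-u)-O(L)$ for $u\geq0$.

{\rm (ii)} We have $\int_0^\infty\tr(D_P-D_P^2)\,du=O(L)$.

{\rm (iii)} For $0\leq\epsilon\leq1$, we have
$\int_0^\infty\|D_P(u+\epsilon)-D_P(u)\|_1du=O(L)$.
\end{lemma}

\begin{proof}
By Assumption \ref{setup} and (\ref{block}),
$\Prob(Z_P\in B(x,e^u))\preceq e^{-n(L-u)/2}$ for $u \geq 0$. So (i) follows
from Lemma \ref{entropy}. The same lemma gives
$\HH_{Z_P+Z_P'}(0)\leq\frac n2L+O(L)$ for an independent copy $Z_P'$. Now (ii)
follows from Proposition \ref{inverse}, and (iii) from Lemma \ref{smallshift}.
\end{proof}

The trivial bound for an integral of this kind over $[0,L]$ is of order $nL$.
So the estimates in (ii) and (iii), like those in the next section, save a
factor of $n$.

\section{The profiles of resonant blocks}

Throughout this section, $P$ and $Q$ are blocks. For a unit vector
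$a\in\ell^2(P)$ and $\lambda>0$, let
\[
\Omega(a,\lambda)=\big\{\eta\in B(0,\sqrt nR^{1+2/n}):
|\widehat a(\eta/R)|\geq\lambda R^{n/4}\big\}.
\]
A single resonance gives control of all these sets.

\begin{lemma}
\label{cover}
If $\theta$ is resonant for $(P,Q)$, then every set $\Omega(a,\lambda)$ can be
covered by $\preceq\lambda^{-2}$ translates of $\theta(Q-Q)+B(0,1)$.
\end{lemma}

\begin{proof}
There is a unit vector $b\in\ell^2(Q)$ such that the function
$F(x)=\sum_yb(y)e(\theta x\cdot y/R)$ satisfies
$\sum_{x\in P}|F(x)|^2\succeq R^n$. Choose a maximal family
$\eta_1,\dots,\eta_k\in\Omega(a,\lambda)$ such that the sets $\eta_l+\theta Q$
are at distance at least $1$ from each other. By maximality, the sets
$\eta_l+\theta(Q-Q)+B(0,1)$ cover $\Omega(a,\lambda)$. It remains to bound $k$.

Put $c_l=\widehat a(\eta_l/R)$, $s=\sum_l|c_l|^2$, and
$g(x)=\sum_lc_le(x\cdot\eta_l/R)$. Then
\[
s=\sum_{x\in P}a(x)\overline{g(x)}\leq\|g\|_{\ell^2(P)} .
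\]
For each $z$, the function $x\mapsto g(x)F(x+z)$ is an exponential sum with the
$1$-separated frequencies $\eta_l+\theta y$. The squared moduli of its
coefficients add up to $s$. By Lemma \ref{sieve},
\[
R^ns^2\preceq\sum_{x,x'\in P}|g(x)F(x')|^2
\leq\sum_{z\in P-P}\ \sum_{x\in P}|g(x)F(x+z)|^2\preceq R^{n/2}R^ns .
\]
Thus $k\lambda^2R^{n/2}\leq s\preceq R^{n/2}$.
\end{proof}

\begin{prop}
\label{duality}
If $\theta$ is resonant for $(P,Q)$ and $\ell=L-\log(4\pi\theta)$, then
\[
\int_0^\ell\|D_P(u)+D_Q(\ell-u)-\Id\|_1du=O(L).
\]
\end{prop}

\begin{proof}
Let $\varrho=1_P*1_{-P}$. Then $\varrho\leq|P|$ and
$\|\varrho\|_{\ell^2}^2\geq|P|^4/|P-P|\succeq R^{3n/2}$. Fix a smooth function
$\chi$ supported in $B(0,1/3)$ with $\|\chi\|_{L^2}=1$, and put
\[
\psi=\|\varrho\|_{\ell^2}^{-1}\sum_z\varrho(z)\chi(\cdot-z),
\qquad\text{so that}\qquad
\widehat\psi=\|\varrho\|_{\ell^2}^{-1}|\widehat{1_P}|^2\,\widehat\chi .
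\]
Let $Z_1$ and $\Xi$ have densities $|\psi|^2$ and $|\widehat\psi|^2$, and let
$Z_2=R\,\Xi$. We take these vectors independent of $Z_P$ and $Z_Q$. We will
compare $Z_1$ with $Z_P$, and $Z_2$ with $\theta Z_Q$.

The densities of $Z_1$ and $Z_2$ are $\preceq R^{-n/2}$. So each of the four
vectors $Z_1$, $Z_2$, $Z_P$, $\theta Z_Q$ lies in any given unit ball with
probability $\preceq R^{-n/2}$. By Lemma \ref{entropy}(i), each of them has
$\HH(0)\geq\frac n2L-O(L)$. We claim that
\begin{equation}
\label{sums}
\HH_{Z_1+Z_P}(0)\leq\tfrac n2L+O(L)\qquad\text{and}\qquad
\HH_{Z_2+\theta Z_Q}(0)\leq\tfrac n2L+O(L).
\end{equation}
The first bound follows from Lemma \ref{entropy}(iii), because $Z_1+Z_P$ lies
in $P-P+P+B(0,1)$. For the second, let $a=|P|^{-1/2}1_P$. Since
$\int|\widehat{1_P}|^2|\widehat\chi|^2=|P|$, we have
\[
\Prob\big(|\widehat a(\Xi)|<\lambda R^{n/4}\big)
\leq\lambda^2R^{n/2}|P|^2\|\varrho\|_{\ell^2}^{-2}\preceq\lambda^2 .
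\]
Also, $\Ex|\Xi|^2=(2\pi)^{-2}\|\nabla\chi\|_{L^2}^2\lesssim1$, so
$\Prob(|\Xi|>R^{2/n})\lesssim R^{-4/n}$. Hence there is a $\lambda\succeq1$
with $\Prob(Z_2\notin\Omega(a,\lambda))\leq1/n$. By Lemma \ref{cover},
\[
N(\Omega(a,\lambda)+\theta Q)\preceq|Q-Q+Q|\preceq R^{n/2}.
\]
Since $\Ex|Z_2+\theta Z_Q|^2\leq R^4$, Lemma \ref{entropy}(iii) gives the
second bound in (\ref{sums}).

Lemma \ref{compare} now yields
\begin{equation}
\label{close}
\int_0^\infty\|D_{Z_1}(u)-D_P(u)\|_1du
+\int_0^\infty\|D_{Z_2}(u)-D_Q(u-\log\theta)\|_1du=O(L).
\end{equation}
By Proposition \ref{uncertainty}, the matrix
$\Delta(u)=D_{Z_1}(u)+D_{Z_2}(L-\log4\pi-u)-\Id$ is non-negative. For
$0\leq u\leq\ell$ the argument of $D_{Z_2}$ is non-negative too. Therefore
\[
\int_0^\ell\|\Delta(u)\|_1du=\int_0^\ell\tr\Delta(u)\,du
\leq\HH_{Z_1}(0)+\HH_{Z_2}(0)-n\ell\leq n(L-\ell)+O(L),
\]
where the last step uses (\ref{sums}) and the monotonicity in Lemma
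\ref{compare}. Since $\theta\leq R^{2/n}$, we have $n(L-\ell)=O(L)$. Together
with (\ref{close}), this proves the proposition.
\end{proof}

Two resonances make the profile of $Q$ almost invariant under a translation.

\begin{prop}
\label{shift}
Suppose $\theta_2<\theta_1$ are both resonant for $(P,Q)$, and
$h=\log\frac{\theta_1}{\theta_1-\theta_2}$ is at most $L$. Then
\[
\int_0^{L-h}\|D_Q(u)-D_Q(u+h)\|_1du=O(L).
\]
\end{prop}

\begin{proof}
There is a unit vector $a\in\ell^2(P)$ with
$\sum_{y\in Q}|\widehat a(\theta_2y/R)|^2\succeq R^n$. This sum has
$\preceq R^{n/2}$ terms, each at most $|P|\preceq R^{n/2}$. So there are
$Q'\subset Q$ and $\lambda\succeq1$ such that $|Q'|\succeq R^{n/2}$ and
$\theta_2Q'\subset\Omega(a,\lambda)$. Lemma \ref{cover}, applied with
$\theta_1$, gives
\[
N(\theta_1(Q+Q)-\theta_2Q')\preceq|Q+Q+Q-Q|\preceq R^{n/2}.
\]
By (\ref{ruzsa}) with $U=\theta_1(Q+Q)$, $V=\theta_2Q'$, and $W=\theta_2Q$, it
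follows that $N(\theta_1(Q+Q)-\theta_2Q)\preceq R^{n/2}$. This last set
contains $\theta_1(Q+e^{-h}Q)$, and $\theta_1\geq1$. Thus
$N(Q+e^{-h}Q)\preceq R^{n/2}$.

Let $Z=Z_Q+e^{-h}Z_Q'$, where $Z_Q'$ is an independent copy of $Z_Q$. Then
$\HH_Z(0)\leq\frac n2L+O(L)$. By Lemma \ref{compare}, $D_Z(u)$ dominates both
$D_Q(u)$ and $D_Q(u+h)$. So
\[
\|D_Q(u)-D_Q(u+h)\|_1\leq2\tr\big(D_Z(u)-D_Q(u)\big)+\tr D_Q(u)-\tr D_Q(u+h).
\]
The integral of the right-hand side over $[0,L-h]$ is at most
\[
2\big(\HH_Z(0)-\HH_Q(0)\big)+\HH_Q(0)-\HH_Q(L-h)-\HH_Q(h)+\HH_Q(L).
\]
By Lemma \ref{blockprofile}(i), this is at most $O(L)$.
\end{proof}

\section{Proof of Theorem \ref{coloring}}

\subsection{The colors}

For a block $P$, the matrix-valued function
$s\mapsto L^{-1}\int_0^{sL}D_P(u)\,du$ on $[0,1]$ vanishes at $0$ and is
$1$-Lipschitz in the operator norm. By the Arzel\`a--Ascoli theorem, the set of
all functions with these two properties is totally bounded. We can therefore
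assign to each block one of $\lesssim1$ colors so that
\begin{equation}
\label{samecolor}
\Big\|\int_0^v\big(D_P(u)-D_Q(u)\big)du\Big\|_1\leq L\qquad(0\leq v\leq L)
\end{equation}
whenever $P$ and $Q$ have the same color.

\begin{prop}
\label{few}
If the blocks $P$ and $Q$ have the same color, then the set $T$ of resonant
values of $\theta$ for $(P,Q)$ has measure at most $R^{-1+O(\log n/n)}$.
\end{prop}

Let us first deduce the theorem. Applying Lemma \ref{extract} repeatedly, we
partition $X$ into blocks $P_1,\dots,P_m$ and a remainder $X_0$ such that
$\|\MM_\theta(X_0,X_0)\|\leq R^{n/2-3}$ for all $\theta\in\Theta$. By
(\ref{block}), $m\leq R^{C_1+2}$. We take $X_0$ as one class, with
$T(x,y)=\emptyset$. The other classes are the unions of the $P_i$ of a given
color. For $x\in P_i$ and $y\in P_j$ in the same class, let $T(x,y)$ be the
closed set of resonant values for $(P_i,P_j)$. Then (i) is Proposition
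\ref{few}. The matrix in (ii) consists of at most $m\times m$ submatrices, each
of norm at most $R^{n/2-C_1-5}$. So its norm is at most $R^{n/2-3}$.

It remains to prove Proposition \ref{few}. We may assume that $T$ contains a
point $\theta_0$. Put
\[
\ell=L-\log(4\pi\theta_0),\qquad a(x)=D_P(\ell-x),\qquad b(x)=D_Q(\ell-x).
\]
For an absolute constant $C_2$, to be fixed in a moment, define the closed set
\[
\mathcal V=\Big\{v\in[0,\ell]:\int_0^v\|a(x)+b(v-x)-\Id\|_1dx\leq C_2L\Big\}.
\]
We will bound $|T|$ in terms of $|\mathcal V|$, and then bound $|\mathcal V|$.

\subsection{From resonances to scales}

Let $\theta_2<\theta_1$ be points of $T$, and let $h$ be as in Proposition
\ref{shift}. Suppose that $h+1\leq\ell$, and let $h\leq h'\leq h+1$ and
$v=\ell-h'$. Then $b(v-x)=D_Q(x+h')$, so $\|a(x)+b(v-x)-\Id\|_1$ is at most
\[
\|a(x)+D_Q(x)-\Id\|_1+\|D_Q(x)-D_Q(x+h)\|_1+\|D_Q(x+h)-D_Q(x+h')\|_1 .
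\]
The integrals of these three terms over $[0,v]$ are $O(L)$, by Proposition
\ref{duality}, Proposition \ref{shift}, and Lemma \ref{blockprofile}(iii). We
can therefore fix $C_2$ so that
\begin{equation}
\label{inV}
[\ell-h-1,\ell-h]\subset\mathcal V\qquad\text{for all such }h .
\end{equation}

Fix an integer $1\leq j\leq R^{2/n}$, and put $T_j=T\cap[j,j+1]$ and
$k_0=\lfloor L-5L/n\rfloor$. Let $\mathcal K$ be the set of integers
$0\leq k<k_0$ such that the distance between some two points of $T_j$ lies in
$(e^{-k-1},e^{-k}]$. A subset of $T_j$ of diameter at most $e^{-k}$ is a union
of three sets of diameter at most $e^{-k-1}$. If $k<k_0$ and
$k\notin\mathcal K$, then its own diameter is already at most $e^{-k-1}$. By
induction on $k$, it follows that
\[
|T_j|\leq3^{|\mathcal K|}e^{-k_0}.
\]

Each $k\in\mathcal K$ gives a pair $\theta_2<\theta_1$ in $T_j$, and hence a
number $h=h_k$ with $k+\log j\leq h_k\leq k+\log j+2$. Since $R$ is large,
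$h_k+1\leq L-3L/n+2\leq\ell$. No point lies in more than four of the intervals
$[h_k,h_k+1]$, so (\ref{inV}) gives $|\mathcal K|\leq4|\mathcal V|$. Summing
over $j$, we obtain
\[
|T|\leq e\,R^{-1+7/n}\,81^{|\mathcal V|}.
\]
So Proposition \ref{few} will follow once we show that
$|\mathcal V|=O(L(\log n)/n)$.

\subsection{The measure of $\mathcal V$}

The interval $[L/n,L]$ can be covered by $O(\log n)$ intervals of the form
$[2w,5w/2]$. It therefore suffices to prove that each set
$\mathcal W=\mathcal V\cap[2w,5w/2]$ has measure at most $ML/n$, where $M$ is a
large absolute constant. Suppose instead that $|\mathcal W|>ML/n$. In
particular,
\begin{equation}
\label{wlarge}
L\leq nw/M .
\end{equation}

Let $v<v'$ be points of $\mathcal W$. Comparing both $a(x)$ and $a(x+v'-v)$
with $\Id-b(v-x)$, we get
\begin{equation}
\label{period}
\int_0^{2w}\|a(x)-a(x+v'-v)\|_1dx\leq2C_2L .
\end{equation}

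Consider the graph on $[0,w]$ in which $k$ and $k'$ are adjacent if
$k-k'\in\mathcal W-\mathcal W$. It is connected, because
$\mathcal W-\mathcal W$ contains a neighborhood of $0$ by Steinhaus's theorem.
The set $\mathcal W_0=\mathcal W-\min\mathcal W$ lies in $[0,w/2]$, so for each
vertex $k$ one of the sets $k\pm\mathcal W_0$ lies in $[0,w]$. Thus the
neighborhood of each vertex has measure at least $|\mathcal W|$. Along a
shortest path, the neighborhoods of every third vertex are disjoint. Hence any
two vertices are joined by a path with at most $3w/|\mathcal W|$ edges.
Applying (\ref{period}) to each edge of a path from $0$ to $k$, we find that
\[
\int_0^w\|a(x+k)-a(x)\|_1dx\leq\frac{6C_2Lw}{|\mathcal W|}=O(nw/M)
\qquad(0\leq k\leq w).
\]

Let $\bar a=w^{-1}\int_0^wa$. Averaging the last bound over $k$ gives
$\int_0^w\|a-\bar a\|_1=O(nw/M)$, and therefore
\begin{equation}
\label{constant}
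\int_k^{k+w}\|a(x)-\bar a\|_1dx=O(nw/M)\qquad(0\leq k\leq w).
\end{equation}
The definition of $\mathcal V$ is symmetric in $a$ and $b$, so the same bound
holds for $b$ and $\bar b=w^{-1}\int_0^wb$.

Now take $v\in\mathcal W$ and $k=(v-w)/2\in[0,w]$. The interval $[k,k+w]$ lies
in $[0,v]$ and is preserved by $x\mapsto v-x$. So (\ref{constant}),
(\ref{wlarge}), and the definition of $\mathcal V$ give
\[
\|\bar a+\bar b-\Id\|_1=O(n/M).
\]
On the other hand, $P$ and $Q$ have the same color, so (\ref{samecolor}) and
(\ref{wlarge}) give
\[
\|\bar a-\bar b\|_1\leq2L/w=O(n/M).
\]
Thus $\|\bar a-\frac12\Id\|_1=O(n/M)$, and by (\ref{constant}),
$\int_0^w\|a-\frac12\Id\|_1=O(nw/M)$. The eigenvalues of $a(x)$ lie in $[0,1]$,
where $t-t^2\geq\frac14-|t-\frac12|$. Hence
\[
\int_0^w\tr\big(a(x)-a(x)^2\big)dx\geq\frac{nw}{4}-O(nw/M).
\]
By Lemma \ref{blockprofile}(ii) and (\ref{wlarge}), the left-hand side is
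$O(nw/M)$. This is a contradiction if $M$ is a sufficiently large absolute
constant. Proposition \ref{few} and Theorem \ref{coloring} are proved.

\section{The Schr\"odinger kernel and the main induction argument}

We now fix $c_0=\max(20,2C_0)$, where $C_0$ is the constant in Theorem
\ref{coloring}, and we suppose that $\alpha_n>0$. For $t\in\R$, let
\begin{equation}
\label{kernel}
\begin{split}
K_t(x)&=\int e^{-\pi(1+it)|\xi|^2}e(-x\cdot\xi)\,d\xi\\
&=(1+it)^{-n/2}\exp\Big(-\frac{\pi|x|^2}{1+t^2}\Big)\,
e\Big(\frac{t|x|^2}{2(1+t^2)}\Big).
\end{split}
\end{equation}
Let $\phi(t)=(1-|t|)_+$, so that $\widehat\phi(s)=(\sin\pi s)^2/(\pi s)^2$. For
$\rho>0$ and $\lambda\in\R$, define
\[
\Pi_{\rho,\lambda}=\int\phi(t/\rho)e^{\pi i\lambda t}K_t\,dt .
\]
This is the Fourier transform of the non-negative function
\[
m_{\rho,\lambda}(\xi)=e^{-\pi|\xi|^2}\rho\,
\widehat\phi\big(\rho(|\xi|^2-\lambda)/2\big).
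\]

We call a finitely supported function $w:\Z^n\to[0,\infty)$ \emph{admissible}
if $\sum_{y\in B(x,r)}w(y)\leq r^{\alpha_n}$ for all $x\in\R^n$ and $r\geq1$.
In particular, $w\leq1$. For a kernel $k(x,y)$, let $\|k\|_w$ be the norm of
the matrix $(w(x)^{1/2}k(x,y)w(y)^{1/2})$. A function $k$ of one variable is
identified with the kernel $k(x-y)$.

By the $TT^*$ identity, $\|\Pi_{\rho,\lambda}\|_w$ is the best constant $A$ in
the inequality
\begin{equation}
\label{ttstar}
\sum_xw(x)\,|\widehat{gm_{\rho,\lambda}}(x)|^2\leq A\int|g|^2m_{\rho,\lambda}\,d\xi .
\end{equation}
Also, convolution with $\Pi_{\rho,\lambda}$ on $\ell^2(\Z^n)$ has the
multiplier $\sum_{k\in\Z^n}m_{\rho,\lambda}(\xi+k)\lesssim\rho$. Therefore
\begin{equation}
\label{subadd}
\|\Pi_{\rho,\lambda}\|_{w+w'}\leq\|\Pi_{\rho,\lambda}\|_w+\|\Pi_{\rho,\lambda}\|_{w'}
\qquad\text{and}\qquad
\|\Pi_{\rho,\lambda}\|_w\lesssim\rho\max w .
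\end{equation}
Let $\Lambda(\rho)$ be the supremum of $\|\Pi_{\rho',\lambda}\|_w$ over
$0<\rho'\leq\rho$, $\lambda\in\R$, and admissible $w$. By (\ref{subadd}),
$\Lambda(\rho)\lesssim\rho$.

\begin{prop}
\label{induction}
If $\rho$ is sufficiently large in terms of $n$, then
\[
\Lambda(\rho)\lesssim\Lambda(\rho^{1-1/n})+1 .
\]
\end{prop}

\begin{proof}
Let $\rho_1=\rho^{1-1/n}$ and $R=\lceil\rho^{1+1/n}\rceil$. Since $\rho$ is
large,
\begin{equation}
\label{scales}
2\rho\leq R\leq\rho_1^2\qquad\text{and}\qquad R^{1-2/n}\leq\rho_1/2 .
\end{equation}
Fix $\rho'\leq\rho$, $\lambda\in\R$, and an admissible $w$.

\emph{Reduction to one class.} By (\ref{subadd}), the part of $w$ on which
$w<1/R$ contributes $\lesssim1$, and we discard it. Tile $\R^n$ by the cubes
$Rk+[0,R)^n$, $k\in\Z^n$. In each cube, the support of $w$ satisfies Assumption
\ref{setup} after a translation. We apply Theorem \ref{coloring} there and
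number the classes. Then we split $w$ into $\lesssim1$ parts, according to the
number of the class and the residue of $k$ modulo $2\Z^n$. By (\ref{subadd}),
it suffices to treat one part. So we may assume that the cubes meeting the
support of $w$ are at distance at least $R$ from each other, and that in each
of them the support of $w$ is a single class.

\emph{Short times.} The function $\phi_0(t)=2\phi(t)-\phi(2t)$ takes values in
$[0,1]$ and equals $1$ for $|t|\leq1/2$. We write
$\Pi_{\rho',\lambda}=\Pi^{0}+\Pi^{1}$, where
\begin{align*}
\Pi^{0}&=\int\phi_0(t/\rho_1)\phi(t/\rho')e^{\pi i\lambda t}K_t\,dt\\
&=\int\widehat\phi(s)\big(2\Pi_{\rho_1,\,\lambda+2s/\rho'}
-\Pi_{\rho_1/2,\,\lambda+2s/\rho'}\big)ds .
\end{align*}
Since $\widehat\phi$ is a probability density,
$\|\Pi^0\|_w\leq3\Lambda(\rho_1)$. The remainder has the form
\[
\Pi^1=\int_{\rho_1/2\leq|t|\leq\rho}c(t)K_t\,dt\qquad\text{with }|c|\leq1,
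\]
and it remains to show that $\|\Pi^1\|_w\lesssim1$.

\emph{Different cubes.} By Schur's test and (\ref{kernel}), the pairs $(x,y)$
that lie in different cubes contribute at most
\[
2\rho\sum_{z\in\Z^n,\ |z|\geq R}e^{-\pi|z|^2/(1+\rho^2)}\lesssim1 .
\]
What is left is a direct sum over the cubes. So we may assume that $w$ is
supported on a single class $Y\subset[0,R)^n$. Put $\theta(t)=R|t|/(1+t^2)$. By
(\ref{scales}), $\theta(t)\in\Theta$ whenever $\rho_1/2\leq|t|\leq\rho$. We
split the integral defining $\Pi^1(x-y)$ according to whether or not
$\theta(t)$ belongs to $T(x,y)$.

\emph{Non-resonant times.} Fix $t$. By (\ref{kernel}), $K_t(x-y)$ is the
product of the following factors: a constant of modulus at most
$|t|^{-n/2}\leq R^{1-n/2}$; unimodular functions of $x$ and of $y$; the
Gaussian $\exp(-\pi|x-y|^2/(1+t^2))$; and $e(\pm\theta(t)x\cdot y/R)$. The
Gaussian is an average of the kernels $e(x\cdot\xi)e(-y\cdot\xi)$ with respect
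to a probability measure. So multiplying a matrix by it entrywise does not
increase the norm. Theorem \ref{coloring}(ii) therefore gives
\[
\big\|K_t(x-y)\,1_{\theta(t)\notin T(x,y)}\big\|_w\leq R^{1-n/2}R^{n/2-3}=R^{-2}.
\]
After integration in $t$, this part contributes at most $1$.

\emph{Resonant times.} Let $\kappa=C_0(\log n)/n$. For
$\rho_1/2\leq|t|\leq\rho$ we have $|\theta'(t)|\geq R/(2t^2)\geq1/R$. So, by
Theorem \ref{coloring}(i), for each pair $(x,y)$ the set of such $t$ with
$\theta(t)\in T(x,y)$ has measure at most $2R^\kappa$. In the same range of
$t$, (\ref{kernel}) gives $|K_t(z)|\lesssim(\rho_1+|z|)^{-n/2}$. By Schur's
test and the admissibility of $w$, this part contributes
\[
\lesssim R^\kappa\sup_x\sum_y\frac{w(y)}{(\rho_1+|x-y|)^{n/2}}
\lesssim R^\kappa\sum_{j\geq0}(2^j\rho_1)^{\alpha_n-n/2}
\lesssim R^\kappa\rho_1^{-2\kappa}\leq1 .
\]
Here we used $n/2-\alpha_n\geq2\kappa$ and (\ref{scales}).
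\end{proof}

The map $\rho\mapsto\rho^{1-1/n}$ brings $\rho$ down to a constant depending on
$n$ after at most $n\log\log\rho+1$ steps. Iterating Proposition
\ref{induction}, we obtain a constant $C=C(n)$ such that
\begin{equation}
\label{polylog}
\Lambda(\rho)\leq C(\log\rho)^C\qquad(\rho\geq2).
\end{equation}

\section{Proof of Theorem \ref{main}}

Since $A_{\alpha_n}(\nu)\leq A_\alpha(\nu)$, we may assume that
$\alpha=\alpha_n$ and $A_\alpha(\nu)=1$. Put $\rho=R+\sqrt n$, and define
\[
w(x)=(1+\sqrt n)^{-n}\,\nu(x+[0,1)^n)
\]
for $x\in\Z^n\cap B(0,\rho)$, and $w(x)=0$ at all other points of $\Z^n$. Then
$w$ is admissible.

Let $\eta$ be a smooth probability density supported in $B(0,1/10)$, so that
$|\widehat\eta|\geq1/2$ on $B(0,1)$. Let $F$ be the convolution of $f\,d\sigma$
with $\rho^n\eta(\rho\,\cdot)$. Then $|Ef|\leq2|\widehat F|$ on $B(0,\rho)$.
Since $\sigma(B(\xi,1/\rho))\lesssim\rho^{1-n}$, the Cauchy--Schwarz inequality
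gives $\|F\|_{L^2}^2\lesssim\rho\|f\|_{L^2(S)}^2$. On the support of $F$ we
have $m_{\rho,1}\gtrsim\rho$. We apply (\ref{ttstar}) with $g=F/m_{\rho,1}$ on
this support and $g=0$ elsewhere, and get
\begin{equation}
\label{discrete}
\sum_xw(x)|Ef(x)|^2\lesssim\Lambda(\rho)\,\rho^{-1}\|F\|_{L^2}^2
\lesssim\Lambda(\rho)\|f\|_{L^2(S)}^2 .
\end{equation}

By the Sobolev embedding theorem on unit cubes,
\[
\int_{B(0,R)}|Ef|^2d\nu\lesssim\sum_{|\beta|\leq n}\int_{[0,1]^n}
\sum_xw(x)\,|\partial^\beta Ef(x+z)|^2\,dz .
\]
Each function $\partial^\beta Ef(\cdot+z)$ is of the form $Ef_{\beta,z}$ with
$|f_{\beta,z}|\lesssim|f|$. Applying (\ref{discrete}) to $f_{\beta,z}$ and
using (\ref{polylog}), we conclude that
\[
\int_{B(0,R)}|Ef|^2d\nu\lesssim(\log R)^C\|f\|_{L^2(S)}^2 ,
\]
which proves the theorem.

\end{document}
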